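\documentclass[reqno,10pt]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks
\def\e{\epsilon}\def\R{\mathbb R}\def\TT{\mathbb T}\def\SS{\mathbb S}
\def\T{\mathcal T}\def\D{\mathcal D}\def\E{\mathcal E}\def\HH{\mathcal H}
\def\I{\mathcal I}\def\CC{\mathcal C}\def\one{\mathbf 1}
\def\la{\langle}\def\ra{\rangle}\def\tF{\widetilde F}

\begin{document}
\title[The zero temperature Navier--Stokes--Fourier limit]{The Zero Temperature Navier--Stokes--Fourier Limit of the Boltzmann--Fermi--Dirac Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a gas of hard sphere fermions whose temperature, Mach number and effective mean free path have the same small order $\e$. We prove that global weak solutions of the Boltzmann--Fermi--Dirac equation with well-prepared data converge, at rate $\e$, to solutions of the full incompressible Navier--Stokes--Fourier system. The limiting temperature $\theta$ has variations of order one, the viscosity is proportional to $\theta^{-2}$, the heat conductivity is proportional to $\theta^{-1}$, and viscous heating is present. The limit holds for fluid data of any size, as long as the fluid solution is smooth. No regularity and no distance from saturation are assumed for the kinetic solution. This justifies, for the nonlinear equation, the Fermi liquid transport laws of Abrikosov and Khalatnikov.

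\smallskip
\noindent\textsc{Keywords.} Boltzmann--Fermi--Dirac equation, degenerate Fermi gas, Navier--Stokes--Fourier limit, relative entropy.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{The Boltzmann--Fermi--Dirac equation at low temperature}
The occupation number $0\le F(t,x,v)\le1$, $x\in\TT^3$, $v\in\R^3$, of a dilute gas of hard sphere fermions solves
\[
\partial_tF+v\cdot\nabla_xF=C(F),\qquad
C(F)(v_1)=\iint_{\R^3\times\SS^2}|(v_2-v_1)\cdot\omega|\,\big(P'(F)-P(F)\big)\,d\omega\,dv_2 .
\]
Here $v_3=v_1+((v_2-v_1)\cdot\omega)\omega$, $v_4=v_1+v_2-v_3$, $F_i=F(v_i)$, and
\[
P(F)=F_1F_2(1-F_3)(1-F_4),\qquad P'(F)=(1-F_1)(1-F_2)F_3F_4 .
\]
Collisions conserve mass, momentum and energy, and they decrease the integral of $\eta(F)=F\log F+(1-F)\log(1-F)$. For a ball $B$ with centre $v_B$ and radius $r_B$ put
\[
e_B(v)=\tfrac12\big(|v-v_B|^2-r_B^2\big),\qquad m(z)=\frac1{1+e^z},\qquad
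M_{B,T}=m(e_B/T),\qquad M_{B,0}=\one_B .
\]
These are equilibria of temperature $T\ge0$; see \cite{Lu} for the classification of all equilibria.

We are interested in the degenerate regime $T\to0$, in which the Pauli principle dominates. Only a shell of width $T$ around the Fermi sphere takes part in collisions, and the collision frequency is of order $T^2$. The heat capacity is of order $T$, and thermal expansion disappears. Let the temperature and the Mach number both be of order $\e$. To obtain an effective mean free path of order $\e$, the bare mean free path must be $\e^3$. The scaled equation is
\begin{equation}\label{bfd}
\T F:=\e\,\partial_tF+v\cdot\nabla_xF=\e^{-3}C(F),\qquad F|_{t=0}=F_0 .
\end{equation}
In this scaling the kinetic and thermal energies are both of order $\e^2$. Friction therefore changes the temperature by an amount comparable to the temperature itself, while the density stays constant to leading order.

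\subsection{Well-posedness and hydrodynamic limits}
Let $C_R$ be the operator in which only collisions with $|v_1-v_2|\le R$ are kept. Its kernel is integrable, so by Dolbeault \cite{Do} the equation $\T F=\e^{-3}C_R(F)$ has a unique global solution $0\le F^R\le1$ for every datum $0\le F_0\le1$ of finite energy. We call any weak-$\star$ limit of $F^R$ along a sequence $R\to\infty$ an \emph{admissible solution} of \eqref{bfd}. Admissible solutions always exist. They are the global weak solutions given by the compactness theorem of Lions \cite[Section V and Remark V.1]{Li}, which shows that such limits solve the equation in the sense of distributions. Our proofs use only their definition.

Fluid limits at a fixed positive temperature were derived formally by Zakrevskiy \cite{Za}. Jiang, Xiong and Zhou \cite{JXZ} justified the incompressible Navier--Stokes--Fourier limit for small classical solutions. Jiang, Wang and Zhou \cite{JWZ} lowered the regularity, and Gervais \cite{Ge} obtained rates and initial layers. For weak solutions, Allemand \cite{Al} studied the incompressible Euler limit, and Sampaio \cite{Sa} proved the acoustic and Stokes--Fourier limits. For the classical Boltzmann equation, the program of \cite{BGL} led to Leray solutions \cite{GSR}, and a system with viscous heating was derived in \cite{BLUY,GL}. In all these limits the temperature is a small fluctuation and the transport coefficients are constants.

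At low temperature, Abrikosov and Khalatnikov \cite{AK} predicted from the linearized equation that the viscosity behaves like $T^{-2}$ and the conductivity like $T^{-1}$. Their integral equations were solved in \cite{BS,JSW}. The mathematical study of this regime was started by Anwasia and Ars\'enio \cite{AA1,AA2}, who treated fluctuations around the ground state in the acoustic scaling. To our knowledge no viscous limit has been proved at vanishing temperature.

There are two obstacles. First, the coercivity of the collision operator degenerates as $T\to0$, and entropy production bounds such as those of \cite{Bo} require $F$ to stay away from $1$. Second, a weak solution may contain regions much colder than $\e$, where the viscosity is unbounded. We overcome the first with a coercivity estimate at the natural scale of $F$, and the second by following characteristics over a distance $\sqrt\e$.

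The general scheme is the relative entropy method \cite{SR}, with the entropy weighted by the reference temperature as in Feireisl and Novotn\'y \cite{FN}. The weak continuity of $P-P'$ goes back to \cite{Li}. The link between collision integrals and $L^4$ norms of Fourier transforms is familiar from restriction theory \cite{Fo}.

\smallskip\noindent\textbf{Notation.} We write $[z]=1+|z|$, $n=m(1-m)$, $\Lambda F=\log\frac F{1-F}$, $\Delta\gamma=\gamma_1+\gamma_2-\gamma_3-\gamma_4$, and $\la g\ra=\e^{-1}\int g\,dv$. The unit ball is $B_0$. We put $\ell_B=\min(|e_B|,1)$, $e=e_{B_0}$, $\ell=\ell_{B_0}$, and $d(B,B')=|v_B-v_{B'}|+|r_B-r_{B'}|$. All balls below satisfy $d(B,B_0)\le\frac1{10}$. The relative entropy is
\[
H(F|G)=F\log\frac FG+(1-F)\log\frac{1-F}{1-G},\qquad
\HH_\e(F|G)=\int_{\TT^3}\la H(F|G)\ra\,dx .
\]
The factor $\e^{-1}$ compensates for the volume of the shell: two equilibria of temperatures $\e$ and $2\e$ have relative entropy $\HH_\e$ of order one.

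\subsection{Main results}
The limit is the system
\begin{equation}\label{nsf}
\left\{\begin{aligned}
&\partial_tu+u\cdot\nabla u+\nabla p=\nabla\cdot\Big(\frac{\nu_*}{\theta^2}(\nabla u+\nabla u^{\mathsf T})\Big),\qquad\nabla\cdot u=0,\\
&\pi^2\theta\,(\partial_t\theta+u\cdot\nabla\theta)=\nabla\cdot\Big(\frac{\kappa_*}\theta\nabla\theta\Big)+\frac{\nu_*}{2\theta^2}|\nabla u+\nabla u^{\mathsf T}|^2 .
\end{aligned}\right.
\end{equation}
It conserves $\int(|u|^2+\pi^2\theta^2)\,dx$. It is parabolic for $\theta>0$, and the usual energy method gives a local smooth solution for smooth data of any size. To define the coefficients, let $K$ be the integral operator on $\R$ with the positive kernel
\[
K(z,y)=\frac{z-y}2\Big(\coth\frac{z-y}2+\tanh\frac y2\Big),\qquad\text{and put}\quad a(z)=\frac{\pi^2+z^2}2 .
\]
Let $\psi_1,\psi_2$ be the bounded solutions, constructed in Lemma \ref{psi}, of
\begin{equation}\label{ak}
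a\psi_1-\tfrac13K\psi_1=z,\qquad a\psi_2-\tfrac15K\psi_2=1 .
\end{equation}
These are the equations of \cite{AK} for hard spheres. Then
\[
\nu_*=\frac1{80\pi^2}\int_\R\psi_2\,n\,dz>0,\qquad\kappa_*=\frac1{16\pi^2}\int_\R z\psi_1\,n\,dz>0 .
\]
To a solution of \eqref{nsf} we attach the local equilibrium
\[
M_\e(t,x,v)=m\Big(\frac{|v-\e u(t,x)|^2-1}{2\e\,\theta(t,x)}\Big).
\]
The first theorem is a stability estimate that is uniform down to zero temperature.

\begin{theorem}\label{th1}
Let $(u,\theta,p)$ be a smooth solution of \eqref{nsf} on $[0,t_*]\times\TT^3$ with $\theta>0$. There are $\e_0,c_0,C>0$ with the following property. Let $0<\e\le\e_0$, and let $0\le F_0\le1$ be measurable with
\[
H_0:=\HH_\e(F_0|M_\e(0))\le c_0\,\e^{7/4}.
\]
Then every admissible solution of \eqref{bfd}, and also every $F^R$ with $R\ge\e^{-7}$, satisfies
\begin{equation}\label{main}
\HH_\e(F(t)|M_\e(t))\le C(H_0+\e^2)\qquad\text{for a.e. }t\in[0,t_*].
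\end{equation}
\end{theorem}

The second theorem gives the convergence of the fluid variables.

\begin{theorem}\label{th2}
Under the assumptions of Theorem \ref{th1}, the three quantities
\[
\frac1\e\Big(\int F\,dv-\frac{4\pi}3\Big),\qquad
\frac1\e\int vF\,dv-\frac{4\pi}3u,\qquad
\frac1{\e^2}\int e\,(F-\one_{B_0})\,dv-\frac{2\pi}3\big(|u|^2+\pi^2\theta^2\big)
\]
are bounded by $C(\sqrt{H_0}+\e)$ in $L^\infty(0,t_*;L^1(\TT^3))$.
\end{theorem}

The choice $F_0=M_\e(0)$ is allowed, and so are rough perturbations of it, which may take the values $0$ and $1$. There is no smallness condition on $u$, on the oscillation of $\theta$, or on $t_*$. We do not know whether $H_0\to0$ alone suffices, and we say nothing about times after a singularity of \eqref{nsf}.

Section \ref{s2} contains the estimates for the collision operator. Section \ref{s3} proves the uniform entropy estimate. The two theorems are deduced in Section \ref{s4}.

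\section{Some basic estimates}\label{s2}
\subsection{The collision measure}
The measure
\[
d\mu=|(v_2-v_1)\cdot\omega|\,d\omega\,dv_1dv_2=2\,\delta(v_1+v_2-v_3-v_4)\,\delta(\Delta e)\,dv_1\cdots dv_4
\]
is invariant under translations and under the usual exchanges of particles. We write $d\mu=d\mu^{v_i}dv_i$, and $\mu_R$ for the restriction to $|v_1-v_2|\le R$. Let $v_i=r_i\omega_i$. Put $q_{ij}=|v_i+v_j|$ if $\{i,j\}$ is $\{1,2\}$ or $\{3,4\}$, and $q_{ij}=|v_i-v_j|$ otherwise.

\begin{lemma}\label{pair}
Let $\{i,j,l,l'\}=\{1,2,3,4\}$. The image of $\mu$ under $(v_i,v_j,e_l)$ is
\begin{equation}\label{law}
\frac{4\pi}{q_{ij}}\,\one_{\{|r_l-r_{l'}|<q_{ij}<r_l+r_{l'}\}}\,dv_i\,dv_j\,de_l ,
\end{equation}
where $r_{l'}$ is fixed by $\Delta e=0$. The image of $\mu^{v_i}$ under $(e_j,e_l)$ has density $16\pi^2\min(r_1,\dots,r_4)/r_i\le16\pi^2$.
\end{lemma}
\begin{proof}
We have $dv=r\,de\,d\omega$. Under $d\omega_ld\omega_{l'}$, the vector $r_l\omega_l\pm r_{l'}\omega_{l'}$ has density $2\pi/(r_lr_{l'}q)$ at points of length $q\in(|r_l-r_{l'}|,r_l+r_{l'})$. This gives \eqref{law}. Next, $d\omega_j=q\,dq\,d\varphi/(r_ir_j)$, where $q=q_{ij}$ and $\varphi$ is the azimuth about $\omega_i$. By $\Delta e=0$, the admissible $q$ fill an interval of length $2\min(r_1,\dots,r_4)$.
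\end{proof}

We shall use the classical identity, valid for spherical harmonics $Y_d$ of degree $d$,
\begin{equation}\label{fh}
\int_{\SS^2}\frac{Y_d(\omega')}{|\omega-\omega'|}\,d\omega'=\frac{4\pi}{2d+1}Y_d(\omega).
\end{equation}

Distances are measured by
\[
s(F,G)=\sin\big(\arcsin\sqrt F-\arcsin\sqrt G\big)=\sqrt{F(1-G)}-\sqrt{G(1-F)} .
\]
The function $|s|$ obeys the triangle inequality, and $s(F,\one_B)^2=|F-\one_B|$. It changes by a bounded factor if the same bounded number is added to $\Lambda F$ and $\Lambda G$. For $G=m(z)$ and $s=s(F,G)$ we have the elementary bounds
\begin{gather}
F-G=2\sqrt{n(z)}\,s+O(s^2),\qquad s^2\le H(F|G)\le C[z]s^2,\label{el1}\\
[z]s^2\le[z]|F-G|\le\delta^{-1}H(F|G)+C\delta e^{-|z|/2}\qquad(0<\delta\le\tfrac14),\label{el2}\\
|\eta(F)|=|\eta(1-F)|\le(y+1)F+e^{-y}\qquad(y\ge0).\label{el3}
\end{gather}
The upper bound in \eqref{el1} follows from $x\log x-x+1\le C(1+\log_+x)(\sqrt x-1)^2$. The last bound in \eqref{el2} is Young's inequality $y(F-G)\le H(F|G)+y^2e^{|y|}n(z)$ with $y=\pm\delta[z]$.

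Put
\[
Z(F)=\sqrt{P(F)}-\sqrt{P'(F)},\qquad D(F)=\int Z(F)^2\,d\mu .
\]
Let $M=M_{B,T}$ and $s=s(F,M)$. Since $Z(M)=0$, the addition formulas for sine and cosine give
\begin{equation}\label{exp}
Z(F)=c_1s_1+c_2s_2-c_3s_3-c_4s_4+O\Big(\sum_{i\ne j}|s_is_j|\Big).
\end{equation}
Here
\[
c_1=\sqrt{(1-M_1)M_2(1-M_3)(1-M_4)}+\sqrt{M_1(1-M_2)M_3M_4},
\]
and the other $c_i$ are obtained by the symmetries of $\mu$. If $T>0$ we write $z=e_B/T$, $n_i=n(z_i)$ and $N=P(M)=P'(M)$. Then
\[
c_i=\sqrt{N/n_i}\le2,\qquad\sqrt N\le e^{-(|z_1|+\dots+|z_4|)/4}.
\]

\subsection{Properties of the linear operator}
\begin{lemma}\label{psi}
The equations \eqref{ak} have unique bounded solutions, $\psi_1$ odd and $\psi_2$ even. They are $C^1$ and satisfy
\[
|\psi_d|\le C[z]^{-8/15},\qquad|\psi_d'|\le C[z]^{-1}.
\]
Moreover $\nu_*,\kappa_*>0$.
\end{lemma}
\begin{proof}
The even function $K1$ has second derivative $1$, and $K1(0)=\int y/\sinh y\,dy=\pi^2/2$. So $K1=a$. Thus $a^{-1}K$ is a Markov operator, and it is symmetric in $L^2(an\,dz)$. The Neumann series gives existence, uniqueness and parity. The positivity of $a-K/(2d+1)$ in $L^2(n\,dz)$ gives $\nu_*,\kappa_*>0$.

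For $z>0$,
\[
K(z,y)\le(z-y)\one_{0<y<z}+C[z]\big(e^{-|y|/2}+e^{-|z-y|/2}\big).
\]
Hence, with $b=8/15$,
\[
\limsup_{|z|\to\infty}\frac{K[\,\cdot\,]^{-b}(z)}{a(z)[z]^{-b}}\le\frac2{(1-b)(2-b)}=\frac{225}{77}<3 .
\]
Let $A_\delta=\sup|\psi_d|/([z]^{-b}+\delta)$. The equation for large $|z|$, and the boundedness of $\psi_d$ elsewhere, give $A_\delta\le C+\kappa A_\delta$, with $\kappa<1$ and $C$ independent of $\delta$. This proves the decay. For the derivative, differentiate \eqref{ak} and use $\int|\partial_zK(z,y)|\,dy\le C[z]$.
\end{proof}

It will matter that $\psi_d^2$ is integrable. For $M=M_{B,T}$ with $T>0$ define
\[
L\phi(v_1)=\frac1{T^2n_1}\int N\,\Delta\phi\;d\mu^{v_1}.
\]
Fix $\chi\in C_c^\infty(\frac12,\frac32)$ equal to $1$ near $1$. Write $w=v-v_B$ and $\hat w=w/|w|$.

\begin{lemma}\label{lin}
Let $|r_B-1|\le T\le1$, $d\in\{1,2\}$ and $\phi=\chi(|w|)\psi_d(z)Y_d(\hat w)$. Then
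\[
\sqrt n\,\big|L\phi-16\pi^2z^{2-d}Y_d(\hat w)\big|\le CTe^{-|z|/8}\|Y_d\|_\infty .
\]
\end{lemma}
\begin{proof}
Translate so that $w=v$, and normalize $\|Y_d\|_\infty=1$. For $j\ne1$ we compute the contribution of $\phi_j$ from \eqref{law}, using $q=q_{1j}$ as polar variable. The azimuthal mean of $Y_d(\omega_j)$ is $Y_d(\omega_1)$ times the Legendre polynomial evaluated at $\pm(q^2-r_1^2-r_j^2)/(2r_1r_j)$. So the angular integral is Lipschitz in the radii near $r_1=\dots=r_4=1$, and at that point it is given by \eqref{fh}. The contribution of $\phi_j$ to $n_1L\phi$, up to its sign in $\Delta\phi$, is therefore
\[
\iint_{\R^2}N\Big(16\pi^2\frac{(\pm1)^d}{2d+1}\psi_d(z_j)Y_d(\omega_1)+O\big(T\textstyle\sum_i[z_i]\big)\Big)dz_2\,dz_3 ,
\]
with the minus sign for $j=2$. Where $T\sum_i[z_i]$ is not small, this form of the error is trivial, because the energy density in Lemma \ref{pair} is bounded. The same formula holds for $j=1$, with $\frac{(\pm1)^d}{2d+1}$ replaced by $1$.

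The identity $\int m(y)m(x-y)\,dy=x/(e^x-1)$ gives
\[
\int N\,dz_2=n_1K(z_1,z_3),\qquad\int N\,dz_3=n_1K(z_1,-z_2).
\]
By the parity of $\psi_d$, the main terms add up to $16\pi^2n_1\big(a\psi_d-\frac1{2d+1}K\psi_d\big)Y_d$. The errors are estimated with $N/\sqrt{n_1}\le2\sqrt N$.
\end{proof}

\subsection{Estimates for the nonlinear terms}
In the next lemma it is essential that the right-hand side is linear in $s^2$, with no smallness assumption.

\begin{lemma}\label{rate}
Let $M=M_{B,T}$ with $T>0$, let $s=s(F,M)$, and put $W=(\sqrt{P(F)}-\sqrt N)^2+(\sqrt{P'(F)}-\sqrt N)^2$. Then for each $i$,
\[
\int[z_i]^{-16/15}\,W\,d\mu\le CT^2\int[z]s^2\,dv .
\]
\end{lemma}
\begin{proof}
By translation and dilation take $B=B_0$. We first claim that, for $0\le g\le1$,
\begin{equation}\label{cou}
\iint\frac{g(v)g(v')}{|v\pm v'|}\,dv\,dv'\le C\int|e|\,g\,dv .
\end{equation}
Since $|v\pm v'|\ge\sqrt{rr'}\,|\omega\pm\omega'|$, the left side is at most $C\int_{\SS^2}(\int g\,r^{3/2}dr)^2d\omega$ by \eqref{fh}. With $y=r^{5/2}$ we have $|r^2-1|r^{1/2}\ge c\min(y,|y-1|)$. Also $(\int g\,dy)^2\le C\int g\min(y,|y-1|)\,dy$, because $0\le g\le 1$. This proves \eqref{cou}.

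By symmetry it is enough to treat $P$. Put $(y_1,\dots,y_4)=(z_1,z_2,-z_3,-z_4)$, so that $\sum y_j=0$ and $N=\prod m(y_j)$. Then
\[
(\sqrt P-\sqrt N)^2\le C\sum_{\emptyset\ne I\subset\{1,2,3,4\}}\ \prod_{j\in I}s_j^2\prod_{j\notin I}m(y_j).
\]
Let $\Omega=[z]^{-16/15}$. Then $\int\Omega\,de\le CT$. By Newton's theorem, also $\int\Omega(v')|v\pm v'|^{-1}dv'\le CT$. There are three cases.

(a) $I$ contains two indices $j,l$ different from $i$. Bound the term by $\Omega_is_j^2s_l^2$, and apply \eqref{law} to $(v_j,v_l,e_i)$. By \eqref{cou} the result is at most $CT\int|e|s^2\,dv$.

(b) $I\setminus\{i\}=\{j\}$. Apply \eqref{law} to $(v_i,v_j,e_l)$. The two remaining factors give
\[
\int m(y_l)m(y_{l'})\,de_l\le CT\big(1+|y_j|+(y_i)_+\big).
\]
The factor with index $i$ is $m(y_i)$ or $s_i^2$, and $m(y)y_+\le1$. So the term is at most
\[
CT\iint\Omega_i\,s_j^2\,\big([z_j]+|z_i|s_i^2\big)\frac{dv_i\,dv_j}{q_{ij}} .
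\]
For the part with $[z_j]$ use Newton's bound. For the other part use $\Omega|z|\le1$ and \eqref{cou}.

(c) $I=\{i\}$. By Lemma \ref{pair}, $\int\prod_{j\ne i}m(y_j)\,d\mu^{v_i}\le CT^2[z_i]^2$. It remains to note that $\Omega[z]^2\le[z]$.
\end{proof}

The following lemma says that excitations far from the Fermi sphere decay quickly.

\begin{lemma}\label{tail}
For each $A\ge1$ there are $J,C$ with the following property. Suppose that $F$ has finite energy, $0<\tau\le1/C$, $0\le T\le A\tau$, and $\int\ell_B|F-\one_B|\,dv\le A\tau^2$. Then $s=s(F,M_{B,T})$ satisfies
\[
\int\ell_B^2\,s^2\,dv\le CD(F)+C\tau^2\int_{|e_B|\le J\tau}s^2\,dv .
\]
\end{lemma}
\begin{proof}
Take $B=B_0$ and assume $J\tau\le1$. The constants in this proof do not depend on $J$. We have $\int\ell s^2\le C\tau^2$. Put $\nu=\ell|e|/(1+|v|)\ge c\ell^2$. Let $\Gamma$ be the set of collisions with
\[
|e_1|\ge J\tau,\qquad-e_2\operatorname{sgn}e_1\in[\ell_1/16,\ell_1/8],\qquad e_3/e_1\in[\tfrac14,\tfrac12].
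\]
On $\Gamma$ we have $e_4/e_1\in[\frac38,\frac34]$, and the four numbers $\ell_i$ are comparable. By Lemma \ref{pair}, $\mu^{v_1}(\Gamma)\ge c\nu(v_1)$ for $|e_1|\ge J\tau$. In \eqref{exp} we have, on $\Gamma$, $c_1\ge\frac14$ and $c_j^2\le4e^{-|e_1|/(4T)}$ for $j\ge2$. Therefore
\[
c\int_{|e|\ge J\tau}\nu s^2\,dv\le D(F)+\sum_{j\ge2}\int_\Gamma e^{-|e_1|/(4T)}s_j^2\,d\mu+\sum_{i\ne j}\int_\Gamma s_i^2s_j^2\,d\mu .
\]
On $\Gamma$ all energies are at most $|e_1|$ in modulus. By Lemma \ref{pair}, the first sum is at most
\[
C\tau^2\int_{|e|\ge J\tau/16}s^2\le CJ^{-2}\int\nu s^2 .
\]

In the second sum we may assume $i\ne2$. Fix $v_i$. The integral of $s_j^2$ over the $v_j$ that occur in $\Gamma$ is at most $C\tau^2/\ell_i\le C\ell_i/J^2$. The integral of $1/q_{ij}$ over those $v_j$ with $q_{ij}\le1/J$ is at most $C\ell_i/J$. Hence
\[
\int s_j^2\,\frac{dv_j}{q_{ij}}\le\frac{C\ell_i}J .
\]
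When $j=2$ we have $|v_2|\le2$, and this improves to $C\ell_i/(J(1+|v_i|))$. Now apply \eqref{law}. If $j\ne2$, take $e_2$ as the third variable; it ranges over a set of length $C\ell_i$. If $j=2$, the third energy ranges over a set of length $C|e_i|$. In both cases the term is at most $CJ^{-1}\int\nu s^2$.

Since $\int\nu s^2<\infty$, both sums can be absorbed for large $J$. Finally, $\nu\le C\tau^2$ where $|e|\le J\tau$, with $C$ now depending on $J$.
\end{proof}

\subsection{Coercivity near the Fermi sphere}
Define the scale of $F$ by
\[
\tau(F)^2=\min_B\int\ell_B|F-\one_B|\,dv .
\]
Since $0\le F\le1$, we have $\int|F-\one_B|\le C(\int\ell_B|F-\one_B|)^{1/2}$ whenever the last integral is at most $1$.

\begin{proposition}\label{coer}
There are $\tau_0,C>0$ with the following property. Let $0\le F\le1$ have finite energy, and let $\tau_1^2:=\int\ell|F-\one_{B_0}|\,dv\le\tau_0^2$. Then there is an equilibrium $M_*=M_{B,T}$ such that
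\[
\tau(F)/C\le T\le C\tau(F),\qquad d(B,B_0)\le C\tau_1,\qquad\int\ell_B|F-\one_B|\,dv\le CT^2,
\]
and
\[
\int(T^2+\ell_B^2)\,s(F,M_*)^2\,dv\le CD(F).
\]
\end{proposition}

The proof is by compactness. Let $\tau_k\to0$. Use the coordinates $(\xi,\omega)\in\R\times\SS^2$ given by $v=r\omega$, $e(v)=\tau_k\xi$, and let $\mu_k$ be $\tau_k^{-3}\mu$ in these coordinates. Then $\mu_k$ converges vaguely to
\[
d\mu_0=d\xi_1d\xi_2d\xi_3\,d\Sigma,\qquad\xi_4=\xi_1+\xi_2-\xi_3,\qquad d\Sigma=2\delta(\Delta\omega)\,d\omega_1\cdots d\omega_4 .
\]
Indeed, parametrize the angles by $v_1+v_2$ and two azimuths, and use dominated convergence.

The pair marginals of $\Sigma$ have densities $4\pi/|\omega_i\pm\omega_j|$. By \eqref{fh}, the quadratic form $\int|\Delta b|^2d\Sigma$ on $L^2(\SS^2)$ acts on harmonics of degree $d$ by the factor $64\pi^2\big(1+\frac{(-1)^d-2}{2d+1}\big)$. Hence, as in \cite{AA1},
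\begin{equation}\label{inv}
b\in L^2(\SS^2),\quad\Delta b=0\ \ \Sigma\text{-a.e.}\quad\Longrightarrow\quad b=b_0+b'\cdot\omega .
\end{equation}
We also use Pexider's theorem: measurable solutions of $g_1(x)+g_2(y)=g(x+y)$ a.e.\ are affine, with a common slope.

\begin{lemma}\label{comp}
\textup{(a)} Let $g_k^1,\dots,g_k^4$ be uniformly bounded, supported in a fixed compact set, and weak-$\star$ convergent to $g^1,\dots,g^4$. Suppose that one of the four sequences is a fixed continuous function. Then
\[
\int\prod_ig_k^i(\xi_i,\omega_i)\,d\mu_k\to\int\prod_ig^i(\xi_i,\omega_i)\,d\mu_0 .
\]

\textup{(b)} Let $\gamma_k$ be bounded in $L^2_{loc}$, and let $\Delta\gamma_k\to0$ in $L^2(\mu_k)$ on compact sets. Then a subsequence converges strongly in $L^2_{loc}$ to a linear combination of $1,\omega,\xi$.

\textup{(c)} Let $0\le f\le1$, $\iint|\xi||f-\one_{\xi<0}|<\infty$, and $P(f)=P'(f)$ $\mu_0$-a.e. Then $f=m((\xi-b_0-b'\cdot\omega)/\vartheta)$ for some $\vartheta\ge0$. For $\vartheta=0$ this means $f=\one_{\xi<b_0+b'\cdot\omega}$.
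\end{lemma}
\begin{proof}
(a) Put $E_kg(t,x)=\iint g\,e^{i(t\xi+rx\cdot\omega)}\,r\,d\xi\,d\omega$, with $r=1$ for $E_0$. By Plancherel's theorem, the integral in (a) is a fixed multiple of
\[
\int_{\R^4}E_kg_k^1\,E_kg_k^2\,\overline{E_kg_k^3}\,\overline{E_kg_k^4}\,dt\,dx .
\]
Each factor converges pointwise, and is bounded in $L^4$ by Lemma \ref{pair}. So a product of three factors converges weakly in $L^{4/3}$. For the fixed continuous function the $L^4$ norms converge, since $\mu_k\to\mu_0$. That factor therefore converges strongly in $L^4$.

(b) Let $\zeta(\xi_1,\xi_2,\xi_3)\ge0$ be continuous with compact support. For $i\ne j$, by \eqref{law}, the form $\int\zeta\,g_ig'_j\,d\mu_k$ has a compactly supported kernel. This kernel is bounded by $C/|\omega_i\pm\omega_j|$ and converges a.e. Use Schur's test near the singularity and the Hilbert--Schmidt norm elsewhere: the operators converge in norm to a compact operator. For $i=j$ the form is multiplication by a function that converges uniformly. The limit function is positive on any given compact set, if $\zeta$ is suitably chosen.

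Extract a weak limit $\gamma$. We have $\int\zeta(\gamma_k-\gamma)_1\Delta\gamma_k\,d\mu_k\to0$, and the terms with $i\ne j$ tend to zero. Hence $\gamma_k\to\gamma$ strongly. It follows that $\Delta\gamma=0$ $\mu_0$-a.e. Pexider's theorem and \eqref{inv} identify $\gamma$.

(c) The function $b(\omega)=\int(f-\one_{\xi<0})\,d\xi$ lies in $L^2(\SS^2)$. Fix a $\Sigma$-generic quadruple of angles, and put $f_i=f(\cdot,\omega_i)$, $b_i=b(\omega_i)$. Let $Q=f_3*f_4$ and $Q'=(1-f_3)*(1-f_4)$. Both are finite and nonnegative, and
\[
Q'(t)-Q(t)=t-t_0,\qquad t_0=b_3+b_4 .
\]
So $Q'>0$ on $(t_0,\infty)$ and $Q>0$ on $(-\infty,t_0)$. Integration in $\xi_3$ gives
\begin{equation}\label{conv}
f_1(x)f_2(y)\,Q'(x+y)=(1-f_1(x))(1-f_2(y))\,Q(x+y)\qquad\text{a.e.}
\end{equation}

If $0<f_1,f_2<1$ a.e., then $\Lambda f_1(x)+\Lambda f_2(y)=\log(Q/Q')(x+y)$. Hence $f_i=m((\xi-b_i)/\vartheta)$ for $i=1,2$, with a common $\vartheta>0$, and $b_1+b_2=t_0$.

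Otherwise, by the symmetries $1\leftrightarrow2$ and $f(\xi)\to1-f(-\xi)$, we may assume that $\{f_1=1\}$ has positive measure. By \eqref{conv}, $f_1(x)=1$ forces $f_2(y)=0$ for $y>t_0-x$. So $y_0=\operatorname{ess\,sup}\{f_2>0\}$ is finite. Let $x_0=\operatorname{ess\,inf}\{f_1<1\}$. Taking $y>y_0$ in \eqref{conv} shows that $Q=0$ on $(x_0+y_0,\infty)$, so $x_0+y_0\ge t_0$. Taking $x<x_0$ gives the opposite inequality. Then \eqref{conv} gives $f_1(x)f_2(y)=0$ for $x+y>t_0$, so $f_1=\one_{\xi<x_0}$. Since $\{f_2=0\}$ has positive measure, the symmetric argument gives $f_2=\one_{\xi<y_0}$. This is the previous conclusion with $\vartheta=0$.

The marginal of $\Sigma$ in $(\omega_1,\omega_2)$ is equivalent to Lebesgue measure, so $\vartheta$ is constant. Finally $\Delta b=0$, and \eqref{inv} applies.
\end{proof}

\begin{proof}[Proof of Proposition \ref{coer}]
The case $\tau(F)=0$ is trivial. A minimizing ball is within $C\tau_1$ of $B_0$. A translation and a dilation move it to $B_0$, and change all quantities by bounded factors. So it suffices to consider a sequence $F_k$ with
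\begin{equation}\label{min}
\int\ell|F_k-\one_{B_0}|=\tau_k^2\to0,\qquad\int\ell_B|F_k-\one_B|\ge c\tau_k^2\quad\text{for all }B\text{ near }B_0 .
\end{equation}
We must find, along a subsequence, equilibria with $d(B,B_0)\le C\tau_k$ and $T$ comparable to $\tau_k$ that satisfy the last inequality of the proposition, with constants independent of $k$. The bound on $\int\ell_B|F_k-\one_B|$ is then automatic.

By Lemma \ref{tail},
\[
\int(\tau_k^2+\ell^2)\,s(F_k,M_{B_0,\tau_k})^2\le C\big(D(F_k)+\tau_k^3\big).
\]
We may therefore assume $D(F_k)=o(\tau_k^3)$. Let $f_k$ be $F_k$ in the coordinates $(\xi,\omega)$. Then $Z(f_k)\to0$ in $L^2(\mu_k)$.

\emph{Step 1. The weak limit.} Lemma \ref{tail} with $T=0$ gives $\int\ell^2|F_k-\one_{B_0}|\le C\tau_k^3$. Hence, for fixed $A$ and large $k$,
\begin{equation}\label{tight}
\int_{|e|\ge A\tau_k}\ell\,|F_k-\one_{B_0}|\,dv\le C\tau_k^2/A .
\end{equation}
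Let $f$ be a weak-$\star$ limit of $f_k$. In
\[
P-P'=f_1f_2(1-f_3-f_4)-f_3f_4(1-f_1-f_2)
\]
each monomial omits one index. Test against products of continuous functions: Lemma \ref{comp}(a) gives $P(f)=P'(f)$. So $f$ has the form given in Lemma \ref{comp}(c).

Suppose that $\vartheta=0$. Then $f$ is an indicator function, so $f_k\to f$ strongly in $L^1_{loc}$. Let $B_k$ be the ball with $e_{B_k}=e-\tau_k(b_0+b'\cdot v)$. With \eqref{tight} we get $\int\ell_{B_k}|F_k-\one_{B_k}|=o(\tau_k^2)$, contrary to \eqref{min}. Thus $\vartheta>0$.

\emph{Step 2. Strong convergence.} Fix $A$, and let $E_k=\{|\xi|\le A,\ f_k\ge1-\delta\}$. Let $g$ be a weak-$\star$ limit of $\one_{E_k}$. Choose continuous, nonnegative, compactly supported $\zeta_2,\zeta_3,\zeta_4$ such that $f\le\frac14$ on the supports of $\zeta_3$ and $\zeta_4$, and such that $\zeta=\prod\zeta_i(\xi_i)$ has a positive integral in $(\xi_2,\xi_3)$ whenever $|\xi_1|\le A$.

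We have $P-P'\ge f_1f_2(1-f_3-f_4)-(1-f_1)$. Multiply this inequality for $f_k$ by $\zeta\one_{E_k}(\xi_1,\omega_1)$ and integrate. Lemma \ref{comp}(a) gives
\[
0\ge\int\zeta\,g_1\Big(\frac{1-\delta}2f_2-\delta\Big)d\mu_0 .
\]
Since $f$ is bounded below on the support of $\zeta_2$, we get $g=0$ for small $\delta=\delta(A)$. So $|E_k|\to0$. The set where $f_k\le\delta$ is treated symmetrically.

Hence there is a locally bounded sequence $\gamma_k$ which, on each compact set, equals $\Lambda f_k$ outside a set of measure tending to zero. For collisions that avoid this set, $|\Delta\gamma_k|=|\log(P/P')|\le C|Z(f_k)|$. Lemma \ref{comp}(b) now applies, and shows that $f_k\to f$ in $L^1_{loc}$ along a subsequence.

\emph{Step 3. Linearization.} Consider the equilibria $m((\xi-\lambda_0-\lambda'\cdot v)/\lambda_4)$, with $\lambda$ in a small closed ball around $(b_0,b',\vartheta)$. Lemma \ref{tail} applies to all of them. It gives $A$ such that, for $s=s(F_k,M_{B,T})$ and any $M_{B,T}$ in this family,
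\begin{equation}\label{red}
\int(T^2+\ell_B^2)s^2\,dv\le CD(F_k)+C\tau_k^3\iint_{|\xi|\le A}s^2\,d\xi\,d\omega .
\end{equation}
Let $M_k$ minimize the last integral, call the minimum $d_k^2$, and put $s_k=s(F_k,M_k)$, $n_k=M_k(1-M_k)$. By Step 2, the minimizing parameters tend to $(b_0,b',\vartheta)$, and $s_k\to0$ in $L^1_{loc}$. In view of \eqref{red}, it remains to exclude that $d_k>0$ and $D(F_k)=o(\tau_k^3d_k^2)$.

In that case $\gamma_k=s_k/(d_k\sqrt{n_k})$ is bounded in $L^2_{loc}$ by \eqref{red}. Since $s_k$ is bounded and tends to $0$ in $L^1_{loc}$, the potentials $\iint s_k^2\,|\omega\pm\omega'|^{-1}d\xi'd\omega'$ over compact sets tend to zero uniformly. So by \eqref{law} the remainder in \eqref{exp} is $o(d_k)$ in $L^2(\mu_k)$ on compact sets. Hence $\Delta\gamma_k\to0$ there, and $\gamma_k$ converges strongly to some $\gamma\in\operatorname{span}(1,\omega,\xi)$, with $\iint_{|\xi|\le A}f(1-f)\gamma^2=1$.

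On the other hand, the Euler--Lagrange equations of the minimization are
\[
\iint_{|\xi|\le A}s_k\sqrt{1-s_k^2}\,\sqrt{n_k}\;(1,v,\xi)\,d\xi\,d\omega=0 .
\]
Divide by $d_k$ and pass to the limit. This gives $\gamma=0$, a contradiction.
\end{proof}

\section{The uniform entropy estimate}\label{s3}
We fix the fluid solution of Theorem \ref{th1}. Constants may depend on it, but not on $\e$ or $R$. Throughout, $\e$ is small, $R\ge\e^{-7}$, and $F=F^R$.

\subsection{The approximate solution and the relative entropy}
Put $D_t=\partial_t+u\cdot\nabla$ and
\[
\varpi=p-\frac{\pi^2\theta^2}2,\qquad w=v-\e u,\qquad z=\frac{|w|^2-1-2\e^2\varpi}{2\e\theta},\qquad M=m(z).
\]
Thus $M=M_{B,\e\theta}$ for a ball $B=B(t,x)$. From now on $n$, $N$, $c_i$ and $L$ refer to this equilibrium. We have
\begin{equation}\label{Tz}
\T\theta=\e D_t\theta+w\cdot\nabla\theta,\qquad
\T(\theta z)=-w\otimes w:\nabla u-\e\,w\cdot(D_tu+\nabla\varpi)-\e^2D_t\varpi .
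\end{equation}
The functions $Y_1=\hat w\cdot\nabla\theta$ and $Y_2=\hat w\otimes\hat w:\nabla u$ are spherical harmonics of degrees $1$ and $2$. Define
\[
\phi=-\frac{\chi(|w|)}{16\pi^2\theta^3}\big(\psi_1(z)Y_1+\psi_2(z)Y_2\big),\qquad G=m(z-\e\phi).
\]
By \eqref{Tz}, $\theta\,\T z=-(Y_2+zY_1)+O(\e[z]^2)$, and $\T z=O([z])$ for $|v|\le2$. Lemmas \ref{psi} and \ref{lin} give
\begin{equation}\label{phi}
|\phi|\le C[z]^{-8/15},\qquad|\T\phi|\le C,\qquad\sqrt n\,|\theta^2L\phi-\T z|\le C\e\,e^{-|z|/8}.
\end{equation}
The next lemma is the only place where the evolution equations in \eqref{nsf} are used.

\begin{lemma}\label{cons}
For $\iota=(1,w,z)$ we have $\e^{-1}\la\iota\,\T G\ra=O(\e)$.
\end{lemma}
\begin{proof}
Let $\rho=\int M\,dv$ and $\sigma=-\la\eta(M)\ra$. The pressure of $M$ is $\frac13\int|w|^2M\,dv=\e\theta\int\log(1+e^{-z})\,dv$. Its gradient is $\e^2(\rho\nabla\varpi+\sigma\nabla\theta)$. Since $\nabla\cdot u=0$ and $\eta'(M)=-z$,
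\[
\e^{-1}\la\iota\,\T M\ra=\big(\e^{-1}D_t\rho,\ \ \rho(D_tu+\nabla\varpi)+\sigma\nabla\theta,\ \ D_t\sigma\big).
\]
We compute with $\la g\ra=\theta\iint g\,|w|\,dz\,d\hat w$ and $|w|=1+O(\e[z])$. Since $\int zn\,dz=0$ and $-\int\eta(m)\,dz=\pi^2/3$, we get $\rho=\frac{4\pi}3+O(\e^2)$ and $\sigma=\frac{4\pi^3}3\theta+O(\e)$. These expansions also hold for first derivatives.

By Taylor's formula and \eqref{phi},
\[
\e^{-1}\la\iota\,\T(G-M)\ra=\nabla\cdot\la w\,\iota\,n\phi\ra-\la n\phi\,\T\iota\ra+O(\e).
\]
Let $\mathsf S=\nabla u+\nabla u^{\mathsf T}$. Up to errors that are $O(\e)$ in $C^1$,
\[
\la wn\phi\ra=0,\qquad\la w\otimes w\,n\phi\ra=-\frac{4\pi}3\frac{\nu_*}{\theta^2}\mathsf S,\qquad
\la wzn\phi\ra=-\frac{4\pi}3\frac{\kappa_*}{\theta^2}\nabla\theta .
\]
Also $\T w=O(\e)$ on the support of $\phi$, and
\[
\la n\phi\,\T z\ra=\frac{4\pi}{3\theta^3}\Big(\frac{\nu_*}2|\mathsf S|^2+\kappa_*|\nabla\theta|^2\Big)+O(\e).
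\]
Add the two contributions. The first component is $O(\e)$. Up to $O(\e)$, the other two are $\frac{4\pi}3$ times the momentum equation and $\frac{4\pi}{3\theta}$ times the temperature equation of \eqref{nsf}.
\end{proof}

The solution $F$ conserves mass and momentum locally, and energy globally. It also satisfies the local entropy inequality
\[
\int\T\eta(F)\,dv+\frac1{4\e^3}\int(P-P')\log\frac P{P'}\,d\mu_R\le0 .
\]
For data with $\delta e^{-|v|^2}\le F_0\le1-\delta$ this is an identity. Indeed, the collision rates are bounded, so $|\Lambda F|\le C_{\delta,\e,R}(1+|v|^2)$ on $[0,t_*]$. The general case follows by approximation, using \eqref{el3}, Fatou's lemma, and the Lipschitz continuity of $C_R$ in $L^1((1+|v|^2)\,dv)$.

Put
\[
h=\la H(F|G)\ra,\qquad\HH(t)=\int_{\TT^3}\theta h\,dx .
\]
We have
\[
\theta H(F|G)=\theta\eta(F)+\theta zF-\e\theta\phi F+\theta\log(1+e^{\Lambda G}),
\]
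and $\e\theta z-|v|^2/2$ is affine in $v$. Test the entropy inequality with $\theta$ and the equation with $\theta\phi$, and use the conservation laws. This gives
\begin{equation}\label{rel}
\HH(t)\le\HH(0)+\int_0^t\!\!\int_{\TT^3}\Big(\Phi(F)-\Phi(G)-\frac\theta{4\e^5}\int\Psi\,d\mu_R\Big)dx\,dt',
\end{equation}
where
\[
\Psi=(P-P')\Big(\log\frac P{P'}-\e\Delta\phi\Big),\qquad
\Phi(F)=\e^{-1}\la\T\theta\,\eta(F)-\T(\theta\Lambda G)F\ra .
\]

\subsection{Microscopic estimate}
In this subsection and the next, $(t,x)$ is fixed. Define $\tF$ by $\Lambda\tF=\Lambda F-\e\phi$. Then $|s(\tF,M)|$ is comparable to $|s(F,G)|$, and $\tF=F$ for $|v|>2$. Put
\[
Z=Z(\tF),\qquad\E=\la[z]\,s(F,G)^2\ra,\qquad\D=\e^{-5}\int Z^2\,d\mu_R+\e^2 .
\]
By \eqref{el1} and \eqref{el2}, $ch\le\E\le C(1+h)$. Since $|e|\le C\e[z]$, we also have
\begin{equation}\label{en}
\int|e|\,|\tF-\one_{B_0}|\,dv\le C\e^2(1+\E),\qquad\int_{|v|>2}|v|^2F\,dv\le C\e^2(\E+\e^2).
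\end{equation}
Fix $\beta_1>0$ so small that Proposition \ref{coer} applies to $\tF$ whenever $\E\le\beta_1\e^{-2}$. In that case $\tF$ has bounded mass and energy. Since $Z^2\le\tF_1\tF_2+\tF_3\tF_4$, the collisions removed by the cutoff contribute at most $C/R$ to $D(\tF)$. So
\begin{equation}\label{DR}
D(\tF)\le C\e^5\D\qquad\text{if }\E\le\beta_1\e^{-2}.
\end{equation}
Moreover, at every point,
\begin{equation}\label{Eh}
\E\le C(h+\e^2\D).
\end{equation}
This is clear if $h\ge1$. If $h\le1$, use \eqref{el2} on $|v|>2$. On $|v|\le2$, use Lemma \ref{tail} for $\tF$ and $M$ with $\tau=\e$, together with \eqref{DR}.

\begin{lemma}\label{mic}
Let $\I=\frac1{2\e^4}\int\Delta\phi\,\sqrt N\,Z\,d\mu_R$. Then $|\I|\le C\sqrt\D$, and
\[
\frac1{4\e^5}\int\Psi\,d\mu_R\ge\frac12\D+\I-C(\E+\e^2).
\]
\end{lemma}
\begin{proof}
The first bound follows from $\int N\,d\mu\le C\e^3$. Let $X=P(\tF)$ and $X'=P'(\tF)$. For a factor $\kappa=1+O(\e)$,
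\begin{equation}\label{PX}
P-P'=\kappa\big(e^{\e\Delta\phi}X-X'\big),\qquad\log\frac P{P'}-\e\Delta\phi=\log\frac X{X'} .
\end{equation}
We use the two inequalities
\[
0\le X\log\frac X{X'}-(X-X')\le(X-X')\log\frac X{X'},\qquad(X-X')\log\frac X{X'}\ge4Z^2 .
\]
They give $\Psi\ge3Z^2+\kappa(e^{\e\Delta\phi}-1)(X-X')$.

Now write $X-X'=Z(\sqrt X+\sqrt{X'})$, and let $W$ be as in Lemma \ref{rate} for $\tF$. Young's inequality gives
\[
\Psi\ge2Z^2+2\e\,\Delta\phi\,\sqrt N\,Z-C\e^2|\Delta\phi|^2(W+\e^2N).
\]
By \eqref{phi} and Lemma \ref{rate}, $\int|\Delta\phi|^2W\,d\mu\le C\e^3\E$.
\end{proof}

\subsection{Macroscopic estimate}
Call $(t,x)$ \emph{cold} if $\E\le\beta_1\e^{-2}$ and $\tau(\tF)\le\beta_2\e$. Let $\CC$ be the set of cold points. At a cold point, $\la|\tF-\one_{B'}|\ra\le C\beta_2$ for some ball $B'$, whereas $\frac14\le M\le\frac34$ for $|z|\le1$. We can therefore fix $\beta_2$ so small that
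\begin{equation}\label{cold}
\la|F-G|\,\one_{|z|\le1}\ra\ge c\quad\text{and}\quad h\ge c\qquad\text{on }\CC .
\end{equation}
Call $(t,x)$ \emph{regular} if it is not cold and $\E\le1$.

\begin{lemma}\label{mac}
For every $\delta>0$ there is $C_\delta$ such that, for small $\e$,
\[
\Phi(F)-\Phi(G)-\theta\I\le\delta\D+C_\delta\big(\E+\e^2+\e^{-1/2}\one_\CC\big).
\]
\end{lemma}
\begin{proof}
If $\E>\beta_1\e^{-2}$, then \eqref{Tz}, \eqref{el3} and \eqref{en} give
\[
|\Phi(F)|+|\Phi(G)|\le C\e^{-2}\Big(1+\int|v|^2F\,dv\Big)\le C\E .
\]
Since $|\I|\le C\sqrt\D$, the lemma follows in this case. Assume from now on that $\E\le\beta_1\e^{-2}$.

\emph{Step 1. Preliminaries.} Write $\Phi(F)=\Phi_0(F)-\la\T(\theta\phi)F\ra$, where
\[
\Phi_0(F)=\e^{-1}\la\T\theta\,\eta(F)+\T(\theta z)F\ra .
\]
Let $M'$ be an equilibrium with centre $\e(u+u')$, and put $\rho'=\int M'dv$, $\sigma'=-\la\eta(M')\ra$. By \eqref{Tz}, isotropy and $\nabla\cdot u=0$,
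\begin{equation}\label{eul}
\Phi_0(M')=-\sigma'(D_t\theta+u'\cdot\nabla\theta)-\rho'\big(u'\otimes u':\nabla u+u'\cdot(D_tu+\nabla\varpi)+D_t\varpi\big).
\end{equation}
No negative power of $\e$ remains in this formula.

Let $M_*=M_{B_*,T}$ be the equilibrium given by Proposition \ref{coer} for $\tF$, and let $s_*=s(\tF,M_*)$. By \eqref{en}, $T+d(B_*,B_0)\le C\e\sqrt{1+\E}$. If $T=0$, then $\tF=M_*$. If $T>0$, put
\[
V=\int(1+\ell_{B_*}/T)\,s_*^2\,dv .
\]
Proposition \ref{coer} and \eqref{DR} give
\begin{equation}\label{V}
V\le C\min\big(T,\ \e^5\D/T^2\big).
\end{equation}
Apply \eqref{el3} with $y=|v|+T^{-1/2}$, then \eqref{en} and $F\le2s_*^2+2M_*$. This gives
\begin{equation}\label{far}
\int_{|v|>2}\big(|v||\eta(F)|+|v|^2F\big)\,dv\le C\big(V+\e^2\E+\e^4+T^4\big).
\end{equation}
The same integral for $M_*$ is $O(T^4)$.

\emph{Step 2. Points that are not regular.} Here an error $C(1+\E)$ is allowed. So $\theta\I$ is harmless, and so is $\la\T(\theta\phi)(F-G)\ra$, by \eqref{phi}. We have
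\[
|F-\tF|+|\eta(F)-\eta(\tF)|\le C\e|\eta(\tF)|\le C\e\big([z]|\tF-\one_B|+e^{-|z|}\big),
\]
and the left side vanishes for $|v|>2$. Hence $|\Phi_0(F)-\Phi_0(\tF)|\le C(1+\E)$. In the same way $|\Phi_0(G)-\Phi_0(M)|\le C$. By \eqref{eul}, $|\Phi_0(M)|+|\Phi_0(M_*)|\le C(1+\E)$.

It remains to compare $\tF$ with $M_*$ when $T>0$. Put $z_*=e_{B_*}/T$. By \eqref{el1},
\[
|\tF-M_*|+|\eta(\tF)-\eta(M_*)|\le C[z_*]\big(\sqrt{n(z_*)}\,|s_*|+s_*^2\big).
\]
The integral of the right side over $|v|\le2$ is at most $C(\sqrt{TV}+V)\le C\sqrt{TV}$. With \eqref{far} and \eqref{V} we obtain
\begin{align*}
|\Phi_0(\tF)-\Phi_0(M_*)|&\le C\e^{-2}\sqrt{TV}+C(1+\E)\\
&\le C\min\big(T\e^{-2},\sqrt{\e\D/T}\big)+C(1+\E)\\
&\le\delta\D+C_\delta\min\big(T\e^{-2},\e/T\big)+C(1+\E).
\end{align*}
The last minimum never exceeds $\e^{-1/2}$, and it is bounded by a constant if the point is not cold.

\emph{Step 3. Regular points.} Now $T$ is comparable to $\e$, and $d(B_*,B)\le C\e$. So $M_*=m(z-\lambda\cdot\iota)$, with $\iota=(1,w,z)$ and $\lambda$ in a fixed compact convex subset of $\R^4\times(-\infty,1)$ containing $0$. Put $S^2=V/\e$. On $|z|\le1$ we have $|s(M,M_*)|\ge c|\lambda\cdot\iota|$. Therefore, by \eqref{V},
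\begin{equation}\label{lam}
S^2\le C\e^2\D,\qquad|\lambda|^2\le C\la s(M,M_*)^2\ra\le C(h+\e^2\D).
\end{equation}

Let $G_\lambda=m(z-\lambda\cdot\iota-\e\phi)$. The second derivatives of $\lambda\mapsto\Phi(G_\lambda)$ are bounded uniformly in $\e$. For $\Phi_0(m(z-\lambda\cdot\iota))$ this follows from \eqref{eul}. For the remaining terms it holds because the derivatives of the integrands, including the factor $\e^{-1}$, are $O(e^{-c|z|})$. The gradient at $\lambda=0$ is $-\e^{-1}\theta\la\iota\,\T G\ra$. So Lemma \ref{cons} gives
\begin{equation}\label{a}
|\Phi(G_\lambda)-\Phi(G)|\le C(|\lambda|^2+\e^2).
\end{equation}

Next,
\[
\Phi(F)-\Phi(G_\lambda)=\e^{-1}\big\la\big(\theta\,\T z+\T\theta\,\lambda\cdot\iota-\e\theta\,\T\phi\big)(F-G_\lambda)+\T\theta\,H(F|G_\lambda)\big\ra .
\]
On $|v|\le2$, \eqref{el1} gives $H(F|G_\lambda)\le C[z]s_*^2$ and
\[
F-G_\lambda=2\sqrt n\,s_*+O\big(s_*^2+(|\lambda|+\e)e^{-c|z|}|s_*|\big).
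\]
On $|v|>2$ we use the original form of $\Phi$ and \eqref{far}. Hence
\begin{equation}\label{b}
\Phi(F)-\Phi(G_\lambda)=\frac{2\theta}\e\la\sqrt n\,s_*\,\T z\ra+O\Big(\frac S\e(S+|\lambda|+\e)+\E+\e^2\Big).
\end{equation}

Finally we expand $Z$ around $M_*$ by \eqref{exp}. The coefficients are Lipschitz functions of the angles $\arcsin\sqrt{M_*}$, so they equal $\sqrt{N/n_i}+O(|\lambda|)$. In $\I$ we may replace $\mu_R$ by $\mu$, with an exponentially small error. Also $\int\sqrt N\,d\mu^{v_i}\le C\e^2e^{-|z_i|/4}$. The symmetry of $\mu$ then gives
\begin{equation}\label{c}
\I=\frac2\e\la\sqrt n\,s_*\,\theta^2L\phi\ra+O\Big(\frac S\e(S+|\lambda|)+\e^2\Big).
\end{equation}
By \eqref{phi}, the main terms of \eqref{b} and $\theta\I$ cancel up to $O(S)$. Combining \eqref{a}--\eqref{c},
\[
\Phi(F)-\Phi(G)-\theta\I\le C\Big(|\lambda|^2+\frac S\e(S+|\lambda|+\e)+\E+\e^2\Big).
\]
By \eqref{lam} and $h\le C\E$, this is at most $\delta\D+C_\delta(\E+\e^2)$ for small $\e$.
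\end{proof}

\subsection{The cold set and the uniform estimate}
The bound $h\ge c$ on $\CC$ is not enough to absorb the factor $\e^{-1/2}$ in Lemma \ref{mac}. The transport equation gives more.

\begin{lemma}\label{ray}
There is $\varrho_0>0$ such that, for $\e\le\varrho\le\varrho_0$ and $t\le t_*$,
\[
\int_0^t\!\!\int\one_\CC\,dx\,dt'\le C\varrho\int_0^t\!\!\int(\D+\E)\,dx\,dt'+C\int_0^t\big(\varrho^{-6}\HH^3+\one_{t'\le\e}\HH\big)\,dt' .
\]
\end{lemma}
\begin{proof}
Let $\zeta\in C_c^\infty(-2,2)$, $0\le\zeta\le1$, equal $1$ on $[-1,1]$. Put $g=\zeta(z)(F-G)$. It is supported in a fixed shell $\mathcal S=\{|e|\le C\e\}$, and $\la\one_{\mathcal S}\ra\le C$.

By \eqref{PX} and Young's inequality, $|P-P'|\le C(\e^{-1}Z^2+\e W+\e N)$. Moreover $\int N\,d\mu^{v}\le C\e^2$, and $|\T\zeta(z)|+|\zeta\,\T G|\le C\one_{\mathcal S}$. With Lemma \ref{rate} we get
\begin{equation}\label{Tg}
|\T g|\le C\one_{\mathcal S}+g',\qquad g'\ge0,\qquad\la g'\ra\le C(\D+\E).
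\end{equation}
We also have
\begin{equation}\label{gg}
|g|\le\one_{\mathcal S}\big(C\sqrt h+g''\big),\qquad g''\ge0,\qquad\la\one_{\mathcal S}(g'')^2\ra\le C\e^2\D .
\end{equation}
At regular points this follows from $|g|\le C(|s_*|+|\lambda|)$ and \eqref{lam}. At all other points $h+\e^2\D\ge c$, by \eqref{cold} and \eqref{Eh}, while $|g|\le1$.

Let $(t,x)\in\CC$ with $t\ge\e$. For each $v$, integrate \eqref{Tg} along the characteristic $(t-\e y,x-yv)$, $0\le y\le\varrho$, and use \eqref{gg} at its end. By \eqref{cold},
\[
c\le CU(t,x)+\big\la\one_{\mathcal S}\,g''(t-\e\varrho,x-\varrho v,v)\big\ra+C\varrho+\int_0^\varrho\big\la g'(t-\e y,x-yv,v)\big\ra\,dy,
\]
where $U(t,x)=\la\one_{\mathcal S}\sqrt h(t-\e\varrho,x-\varrho v)\ra$. The term $C\varrho$ is absorbed if $\varrho_0$ is small. So, for $t\ge\e$ and almost everywhere,
\[
\one_\CC\le CU^6+C\big\la\one_{\mathcal S}(g'')^2(t-\e\varrho,x-\varrho v,v)\big\ra+C\int_0^\varrho\big\la g'(t-\e y,x-yv,v)\big\ra\,dy .
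\]
The shell is a union of spheres of radius close to $1$. Hence the Fourier multiplier $\la\one_{\mathcal S}e^{-i\varrho k\cdot v}\ra$ is $O((1+\varrho|k|)^{-1})$. By Sobolev's inequality,
\[
\|U(t)\|_{L^6}\le C\|U(t)\|_{H^1}\le C\varrho^{-1}\HH(t-\e\varrho)^{1/2}.
\]
Integrate the bound for $\one_\CC$ in $x$ and $t$, using translation invariance in $x$ for each $v$. For times less than $\e$, use $\one_\CC\le Ch$.
\end{proof}

\begin{proposition}\label{unif}
There are $c,C>0$ such that, for small $\e$ and $R\ge\e^{-7}$, the condition $\HH(0)\le c\,\e^{7/4}$ implies $\HH(t)\le C(\HH(0)+\e^2)$ on $[0,t_*]$.
\end{proposition}
\begin{proof}
Insert Lemmas \ref{mic} and \ref{mac} into \eqref{rel}, with $\delta=\frac14\min\theta$. Then apply Lemma \ref{ray} with $\varrho=\beta_3\sqrt\e$, and \eqref{Eh}. The terms containing $\D$ on the right have a coefficient at most $C(\beta_3+\e^2)$. For a small fixed $\beta_3$ they are absorbed by the dissipation, and we get
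\[
\HH(t)\le y(t):=\HH(0)+C\int_0^t\Big[\big(1+\e^{-7/2}\HH^2+\e^{-1/2}\one_{t'\le\e}\big)\HH+\e^2\Big]dt' .
\]
The function $y$ is continuous, since $\HH$ is bounded for fixed $\e$ by conservation of energy. As long as $y\le\e^{7/4}$, Gronwall's lemma gives $y\le C'(\HH(0)+\e^2)$, with $C'$ independent of $\e$. For small $c$ and $\e$ this is at most $\frac12\e^{7/4}$. So the bound persists up to $t_*$.
\end{proof}

\section{Limit to the Navier--Stokes--Fourier system}\label{s4}
\subsection{The limit from the entropy estimate}
\begin{proof}[Proof of Theorem \ref{th1}]
By \eqref{el2}, $F_0$ has finite energy. We have $|\Lambda G-\Lambda M_\e|\le C\e$, and
\[
H(F|M_\e)=H(F|G)+(F-G)(\Lambda G-\Lambda M_\e)+H(G|M_\e).
\]
By \eqref{el1}, $H(F|M_\e)\le2H(F|G)+C\e^2n$. The same holds with $G$ and $M_\e$ exchanged. Hence
\[
\HH(0)\le C(H_0+\e^2),\qquad\HH_\e(F^R(t)|M_\e(t))\le C(\HH(t)+\e^2).
\]
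For small $c_0$ and $\e_0$, Proposition \ref{unif} applies and gives \eqref{main} for $F^R$, uniformly in $R\ge\e^{-7}$.

For every time interval $I$, the functional $\int_I\HH_\e(F|M_\e)\,dt$ has a nonnegative convex integrand, so it is weak-$\star$ lower semicontinuous. Therefore \eqref{main} holds for every admissible solution.
\end{proof}

\subsection{Convergence of the fluid variables}
\begin{proof}[Proof of Theorem \ref{th2}]
We have $1+|v|+|e|/\e\le C[\Lambda M_\e]$. Apply \eqref{el2} with $G=M_\e$ and $\delta=\sqrt{H_0}+\e$. By \eqref{main},
\[
\int_{\TT^3}\big\la(1+|v|+|e|/\e)\,|F-M_\e|\big\ra\,dx\le C(\sqrt{H_0}+\e).
\]
It remains to compute the moments of $M_\e$. As in Lemma \ref{cons}, $\int M_\e\,dv=\frac{4\pi}3+O(\e^2)$, and by symmetry $\int vM_\e\,dv=\e u\int M_\e\,dv$. With $e=\e\xi$,
\begin{align*}
\frac1{\e^2}\int e\,(M_\e-\one_{B_0})\,dv
&=\iint\xi\Big(m\Big(\frac{\xi-u\cdot\omega}\theta\Big)-\one_{\xi<0}\Big)d\xi\,d\omega+O(\e)\\
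&=\int_{\SS^2}\Big(\frac{(u\cdot\omega)^2}2+\frac{\pi^2\theta^2}6\Big)d\omega+O(\e)
=\frac{2\pi}3\big(|u|^2+\pi^2\theta^2\big)+O(\e).\qedhere
\end{align*}
\end{proof}

\begin{thebibliography}{99}
\bibitem{AK} A. A. Abrikosov and I. M. Khalatnikov, The theory of a Fermi liquid, \emph{Rep. Prog. Phys.} \textbf{22} (1959), 329--367.
\bibitem{Al} T. Allemand, The incompressible Euler limit of the Boltzmann equation for a gas of fermions, arXiv:1006.4048.
\bibitem{AA1} B. Anwasia and D. Ars\'enio, Quantized collision invariants on the sphere, arXiv:2401.00433.
\bibitem{AA2} B. Anwasia and D. Ars\'enio, Hydrodynamics of degenerate Fermi gases on spherical Fermi surfaces, arXiv:2510.10897.
\bibitem{BGL} C. Bardos, F. Golse and C. D. Levermore, Fluid dynamic limits of kinetic equations II, \emph{Comm. Pure Appl. Math.} \textbf{46} (1993), 667--753.
\bibitem{BLUY} C. Bardos, C. D. Levermore, S. Ukai and T. Yang, Kinetic equations: fluid dynamical limits and viscous heating, \emph{Bull. Inst. Math. Acad. Sin. (N.S.)} \textbf{3} (2008), 1--49.
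\bibitem{Bo} T. Borsoni, Extending Cercignani's conjecture results from Boltzmann to Boltzmann--Fermi--Dirac equation, arXiv:2304.11956.
\bibitem{BS} G. A. Brooker and J. Sykes, Transport properties of a Fermi liquid, \emph{Phys. Rev. Lett.} \textbf{21} (1968), 279--282.
\bibitem{Do} J. Dolbeault, Kinetic models and quantum effects: a modified Boltzmann equation for Fermi--Dirac particles, \emph{Arch. Ration. Mech. Anal.} \textbf{127} (1994), 101--131.
\bibitem{FN} E. Feireisl and A. Novotn\'y, Weak--strong uniqueness property for the full Navier--Stokes--Fourier system, \emph{Arch. Ration. Mech. Anal.} \textbf{204} (2012), 683--706.
\bibitem{Fo} D. Foschi, Global maximizers for the sphere adjoint Fourier restriction inequality, \emph{J. Funct. Anal.} \textbf{268} (2015), 690--702.
\bibitem{Ge} P. Gervais, Incompressible Navier--Stokes limit of non-bilinear kinetic equations and application to the BGK, nonlinear Fokker--Planck and Boltzmann--Fermi--Dirac equations, arXiv:2607.18939.
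\bibitem{GSR} F. Golse and L. Saint-Raymond, The incompressible Navier--Stokes limit of the Boltzmann equation for hard cutoff potentials, \emph{J. Math. Pures Appl.} \textbf{91} (2009), 508--552.
\bibitem{GL} Y. Guo and S. Liu, Incompressible hydrodynamic approximation with viscous heating to the Boltzmann equation, arXiv:1611.05242.
\bibitem{JSW} H. H{\o}jgaard Jensen, H. Smith and J. W. Wilkins, Exact transport coefficients for a Fermi liquid, \emph{Phys. Lett. A} \textbf{27} (1968), 532--533.
\bibitem{JWZ} N. Jiang, C. Wang and K. Zhou, The incompressible Navier--Stokes--Fourier limits from Boltzmann--Fermi--Dirac equation for low regularity data, arXiv:2509.21030.
\bibitem{JXZ} N. Jiang, L. Xiong and K. Zhou, The incompressible Navier--Stokes--Fourier limit from Boltzmann--Fermi--Dirac equation, arXiv:2102.02656.
\bibitem{Li} P.-L. Lions, Compactness in Boltzmann's equation via Fourier integral operators and applications III, \emph{J. Math. Kyoto Univ.} \textbf{34} (1994), 539--584.
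\bibitem{Lu} X. Lu, On spatially homogeneous solutions of a modified Boltzmann equation for Fermi--Dirac particles, \emph{J. Stat. Phys.} \textbf{105} (2001), 353--388.
\bibitem{SR} L. Saint-Raymond, \emph{Hydrodynamic Limits of the Boltzmann Equation}, Lecture Notes in Math. 1971, Springer, 2009.
\bibitem{Sa} P. Sampaio, Hydrodynamic limits for the Boltzmann--Fermi--Dirac equation: acoustic and Stokes--Fourier, arXiv:2609.30231.
\bibitem{Za} T. Zakrevskiy, \emph{Kinetic Models in the Near-Equilibrium Regime}, thesis, \'Ecole Polytechnique, 2015.
\end{thebibliography}
\end{document}
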